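\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\weakto}{\rightharpoonup}
\numberwithin{equation}{section}

\begin{document}

\title[Axially symmetric nonradial solutions]{Axially symmetric nonradial solutions to nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find infinitely many real-valued solutions to
\[
-\Delta u+u=|u|^{p-2}u,\qquad u\in H^1(\R^N),\quad N\ge3,
\]
which are invariant under all rotations about an axis but are not radial. The result holds for every subcritical exponent outside a countable set. For $p\ne 2+4/N$ it gives normalized solutions of any prescribed mass. In $\R^3$ these appear to be the first real nonradial solutions with a continuous group of symmetries. The Palais--Smale condition fails in the axially symmetric class, and we use the Morse index in its place. We show that every nondegenerate radial solution is accompanied by a finite family of solutions with nearly the same total energy and with total index exceeding its own by at most one. A bound of Cwikel--Lieb--Rozenblum type then shows that such families cannot always consist of radial solutions.
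\end{abstract}

\maketitle

\section{Introduction}

Consider the nonlinear Schr\"odinger equation
\[
\mathrm{i}\frac{\partial\Phi}{\partial t}+\Delta\Phi+|\Phi|^{p-2}\Phi=0,\qquad x\in\R^N,
\]
where $N\ge3$ and $2<p<2^*:=2N/(N-2)$. Standing waves $\Phi=e^{\mathrm{i}\lambda t}v(x)$ with a real profile and a prescribed mass correspond to the normalized problem
\begin{equation}\label{eq:norm}
-\Delta v+\lambda v=|v|^{p-2}v,\qquad v\in H^1(\R^N),\qquad \int_{\R^N}v^2\,dx=\rho^2 .
\end{equation}
By the Poho\v{z}aev identity $\lambda>0$, so $v$ is a rescaling of a solution to
\begin{equation}\label{eq}
-\Delta u+u=|u|^{p-2}u,\qquad u\in H^1(\R^N).
\end{equation}
Solutions to \eqref{eq} are the critical points of
\[
J(u):=\frac12\int_{\R^N}(|\nabla u|^2+u^2)\,dx-\frac1p\int_{\R^N}|u|^p\,dx,
\]
and we call $J(u)$ the energy of $u$.

Multiplicity results for problems of this kind are usually obtained in the space of radial functions, which embeds compactly into $L^p(\R^N)$. This is the case in the classical papers \cite{Strauss,BerLions}, and also in the work of Mederski and Szulkin \cite{MS} on normalized solutions to systems. For the single equation \eqref{eq} the radial solutions are now completely known: by Kwong \cite{Kwong} and Tang \cite{Tang} there is, up to sign, exactly one for each number of nodes. The question that remains is what other solutions there are.

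Two constructions of real nonradial solutions are available. Bartsch and Willem \cite{BW2} worked with functions which are invariant under $O(n)\times O(n)\times O(N-2n)$, $n\ge2$, and which change sign when the first two blocks of variables are interchanged. This requires $N\ge4$. See \cite{LorcaUbilla,Mederski,JiLuo} for further developments and \cite{JeanjeanLu} for normalized solutions. Musso, Pacard and Wei \cite{MPW} placed a large number of ground states along a planar network and obtained solutions with a dihedral symmetry. Solutions without any symmetry in the plane were found in \cite{AMPW}, and polygonal solutions for general nonlinearities in $\R^3$ in \cite{ThreeD}.

Neither construction gives a solution which is invariant under $O(N-1)$. In $\R^3$ this axial symmetry is the only continuous symmetry that a nonradial function in $H^1$ can have. It has been studied numerically for related field equations \cite{BrihayeHartmann}, and there are complex-valued vortex solutions with an axially symmetric modulus \cite{Lions86}. To our knowledge, however, no real nonradial axially symmetric solution to \eqref{eq} was known for any $N\ge3$ and any $p$. The purpose of this work is to show that typically there are infinitely many.

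Write $x=(y,z)\in\R^{N-1}\times\R$ and let
\[
X:=\{u\in H^1(\R^N): u(gy,z)=u(y,z)\text{ for all }g\in O(N-1)\}.
\]
By symmetric criticality, critical points of $J|_X$ solve \eqref{eq}. For such a point $u$ we denote by $m(u)$ its Morse index \emph{in the space $X$}. We call $u$ \emph{nonradial} if no translate of $u$ is radial. Our main result is the following.

\begin{Th}\label{th:main}
Let $N\ge3$. There is a countable set $\cP\subset(2,2^*)$ such that for every $p\in(2,2^*)\setminus\cP$ the equation \eqref{eq} has a sequence of nonradial sign-changing solutions $u_n\in X$ with $J(u_n)\to\infty$.

More precisely, let $L>0$ and $1<\alpha<N/2$. The exponents $p$ for which \eqref{eq} has no nonradial solution $u\in X$ with
\begin{equation}\label{eq:ratio}
J(u)>L\,m(u)^\alpha
\end{equation}
form a subset of $\cP$ without accumulation points in $(2,2^*)$.
\end{Th}

For a chain of ground states along the axis the index is at least proportional to the energy. So \eqref{eq:ratio} shows that our solutions are of a different nature. By scaling they give solutions to \eqref{eq:norm} and, for certain ratios of the masses, to the system considered in \cite{MS}:
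\begin{equation}\label{eq:system}
\left\{\begin{array}{l}
-\Delta u_i+\lambda_iu_i=\sum_{j=1}^K\beta_{i,j}u_i|u_i|^{p/2-2}|u_j|^{p/2}\quad\text{in }\R^N,\\[2pt]
\int_{\R^N}u_i^2\,dx=\rho_i^2,\quad i=1,\ldots,K.
\end{array}\right.
\end{equation}

\begin{Cor}\label{cor}
Let $p\in(2,2^*)\setminus\cP$ and $p\ne2+4/N$. Then for every $\rho>0$ the problem \eqref{eq:norm} has infinitely many nonradial solutions in $X$, with pairwise different multipliers. The same is true for \eqref{eq:system} in $X^K$ whenever $\rho_1,\ldots,\rho_K>0$ and $b:=\sum_{j}\beta_{i,j}\rho_i^{p/2-2}\rho_j^{p/2}$ is positive and independent of $i$.
\end{Cor}

There are two difficulties in working in $X$. First, radial functions cannot be excluded by requiring oddness in $z$, because \eqref{eq} has no nontrivial odd solutions \cite{EstebanLions}. Second, $J|_X$ is invariant under the translations $\tau_su(y,z):=u(y,z-s)$, so the Palais--Smale condition fails at every sum of nonzero critical values. For the Emden--Fowler equation in a ball, Kajikiya \cite{Kajikiya} found nonradial solutions by showing that there are more minimax values than radial energies. In $\R^N$ a minimax value may belong to several radial solutions drifting apart, and such a count is inconclusive.

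To keep track of this splitting we define, for an integer $q\ge0$,
\[
\Lambda_q:=\Big\{\sum_{i=1}^lJ(w_i):\ l\ge0,\ w_i\in X\setminus\{0\}\text{ solve \eqref{eq}},\ \sum_{i=1}^lm(w_i)\le q\Big\}.
\]
Let $c_0$ be the ground state energy. A solution $U\in X$ is \emph{nondegenerate} if the kernel of
\[
L_U:=-\Delta+1-(p-1)|U|^{p-2}
\]
in $X$ is spanned by $\partial_zU$. The key step is the next theorem, which holds for all subcritical exponents.

\begin{Th}\label{th:partner}
Let $N\ge3$, $2<p<2^*$, and let $U\ne0$ be a nondegenerate radial solution to \eqref{eq}. Put $E:=J(U)$ and $m:=m(U)$. Then
\[
\Lambda_{m-1}\cap(E-2c_0,E)\ne\emptyset\qquad\text{or}\qquad\Lambda_{m+1}\cap(E,E+c_0)\ne\emptyset .
\]
\end{Th}

It is essential that the level $E+c_0$ is excluded, since it is realized by $U$ together with a distant ground state. To prove the theorem we destroy the homology class carried by $U$ by growing a ground state far away on the axis, with the sign for which the interaction is attractive. The use of an extra bump in a topological argument goes back to Bahri and Coron \cite{BahriCoron}, and the interaction estimate is of the type introduced by Bahri and Li \cite{BahriLi}.

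Theorem \ref{th:main} follows because radial solutions satisfy $m(U)\le CJ(U)^{2/N}$. Since $2/N<1$, a suitably chosen radial solution has too small an index for its energy to be matched by several smaller ones. Estimating the Morse index by a bound on the number of negative eigenvalues is an idea we take from \cite{BahriLions,MS}. The set $\cP$ comes from the following fact.

\begin{Prop}\label{prop:nondeg}
For $k\ge0$ let $\cP_k$ be the set of $p\in(2,2^*)$ for which the radial solution with $k$ nodes is degenerate. Then $\cP_k$ has no accumulation point in $(2,2^*)$.
\end{Prop}

We take $\cP:=\bigcup_k\cP_k$. We do not know whether the exceptional set in Theorem \ref{th:main} can be removed, and our argument does not decide whether a given exponent belongs to $\cP$. In particular, the case $N=3$, $p=4$ is not settled here; see Remark \ref{rem:cubic}.

\medskip

Theorem \ref{th:partner} is proved in Section \ref{sec:partner}. Section \ref{sec:main} contains the index bound and the proofs of Theorem \ref{th:main} and Corollary \ref{cor}. The proof of Proposition \ref{prop:nondeg} concerns ordinary differential equations and is given in Appendix \ref{app}.

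\medskip

\noindent\textbf{Notation.} $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the norm and the inner product in $H^1(\R^N)$, $|\cdot|_q$ is the norm in $L^q(\R^N)$, and $\nu:=(N-2)/2$. Sublevel sets are open: $J^c:=\{u\in X:J(u)<c\}$. $H_q$ denotes singular homology with coefficients in $\Z_2$, and $|\sigma|$ is the support of a chain $\sigma$. Radial functions are also regarded as functions of $r=|x|$.

\section{Proof of Theorem \ref{th:partner}}\label{sec:partner}

We first collect the known facts about radial solutions which are used in the paper.

\begin{itemize}
\item[(R1)] For each $k\ge0$ there is exactly one radial solution $U_k$ to \eqref{eq} which has $k$ zeros in $(0,\infty)$ and is positive for large $r$. The zeros are simple, and every nontrivial radial solution is one of the $\pm U_k$. The operator $L_{U_k}$ has no radial kernel in $H^1(\R^N)$. See \cite{Kwong} for $k=0$ and \cite[Theorems 1, 2 and Sections 3--5]{Tang} for $k\ge1$. The last assertion appears there as the unboundedness of the variation of $U_k$ with respect to the initial value.

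\item[(R2)] $r^{(N-1)/2}e^rU_k(r)$ has a finite positive limit as $r\to\infty$. This is the standard asymptotics of decaying solutions to a linear equation with an exponentially small potential. Every positive solution to \eqref{eq} is a translate of $U_0$ \cite{GNN,Kwong}.

\item[(R3)] Let $c_k:=J(U_k)$. Then $c_0$ is the minimum of $J$ on the Nehari manifold $\{u\ne0:J'(u)[u]=0\}$. More generally, $c_k$ is the minimum of $\sum_{j=0}^kJ(u_j)$ over radial $u_j\ge0$ on this manifold such that $u_j$ vanishes outside $\{r_j\le|x|\le r_{j+1}\}$, for some $0=r_0<\cdots<r_{k+1}=\infty$. Indeed, by \cite{BW1} this minimum is the energy of a radial solution with $k$ zeros, which is $\pm U_k$ by (R1).
\end{itemize}

In particular, every nontrivial solution has energy at least $c_0$. The maximum of $t\mapsto J(tU_0)$ on $[0,\infty)$ equals $c_0$ and is attained only at $t=1$.

Let $\Omega_R:=\{|z|<R\}$ and $X_R:=X\cap H^1_0(\Omega_R)$. Since $N-1\ge2$, the space $X_R$ embeds compactly into $L^p(\Omega_R)$ \cite[Theorem 1.24]{Willem}. Hence $J|_{X_R}$ is a $\mathcal C^2$-functional which satisfies the Palais--Smale condition, and its Hessian is a compact perturbation of the identity.

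\begin{Lem}\label{lem:split}
Let $R_n\to\infty$ and let $u_n$ be a critical point of $J|_{X_{R_n}}$ of Morse index at most $q$. If $J(u_n)\to c\in\R$, then $c\in\Lambda_q$.
\end{Lem}

\begin{proof}
We have $J(u_n)=(\frac12-\frac1p)\|u_n\|^2=(\frac12-\frac1p)|u_n|_p^p$, so $(u_n)$ is bounded. We apply the profile decomposition for bounded sequences in $H^1(\R^N)$, see e.g. \cite[Theorem 1.4]{Mederski}. Along a subsequence there are at most countably many $w_i\ne0$ and points $x_n^i=(y_n^i,s_n^i)$ such that
\[
u_n(\cdot+x_n^i)\weakto w_i,\qquad |x_n^i-x_n^j|\to\infty\ \ (i\ne j),\qquad |u_n|_p^p\to\sum_i|w_i|_p^p .
\]
Each sequence $(y_n^i)_n$ is bounded. Otherwise the rotations of a ball centered at $x_n^i$ would give arbitrarily many disjoint balls, each carrying a fixed amount of $|u_n|_2^2$. After passing to a subsequence and translating $w_i$, we may therefore assume that $y_n^i=0$ and $w_i\in X$.

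Since $w_i\ne0$, the slabs $\Omega_{R_n}-x_n^i$ converge, along a subsequence, either to $\R^N$ or to a half-space. In the second case $w_i$ would be a nontrivial $H^1_0$-solution in a half-space, and there is none by \cite{EstebanLions}. So each $w_i$ solves \eqref{eq} and $c=\sum_iJ(w_i)$. The sum is finite because $J(w_i)\ge c_0$.

Choose subspaces $Y_i\subset X\cap\mathcal C_0^\infty(\R^N)$ of dimension $m(w_i)$ on which $J''(w_i)$ is negative definite. For large $n$ the spaces $\tau_{s_n^i}Y_i$ lie in $X_{R_n}$ and have mutually disjoint supports. As $u_n(\cdot+x_n^i)\to w_i$ in $L^p_{loc}$, the form $J''(u_n)$ is negative definite on their sum. Thus $\sum_im(w_i)\le q$.
\end{proof}

The next lemma takes the place of the deformation lemma.

\begin{Lem}\label{lem:vanish}
If $a<b$ and $\Lambda_q\cap[a,b]=\emptyset$, then $H_q(J^b,J^a)=0$.
\end{Lem}

\begin{proof}
By Lemma \ref{lem:split} there are $\eps\in(0,b-a)$ and $R_0$ such that, for $R\ge R_0$, all critical points of $J|_{X_R}$ with values in $[a-\eps,b+\eps]$ have Morse index greater than $q$.

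Let $\sigma$ be a $q$-chain in $J^b$ with $|\partial\sigma|\subset J^a$. Take $\chi\in\mathcal C_0^\infty(-1,1)$ equal to $1$ near $0$. Then $\chi(z/R)u\to u$ as $R\to\infty$, uniformly for $u$ in the compact set $|\sigma|$. Since $J^a$ and $J^b$ are open, a linear homotopy allows us to assume that $|\sigma|\subset X_R$ for some $R\ge R_0$. Decreasing $\eps$, we may also assume that $J<b-\eps$ on $|\sigma|$ and $J<a-\eps$ on $|\partial\sigma|$.

The set $Z$ of critical points of $J|_{X_R}$ with values in $[a-\eps,b+\eps]$ is compact. By the Marino--Prodi theorem \cite{MarinoProdi} there are functionals $\wt J$ on $X_R$, arbitrarily close to $J$ in $\mathcal C^2$, which satisfy the Palais--Smale condition and have only nondegenerate critical points in a fixed small neighborhood of $Z$. If $\wt J$ is close enough to $J$, then $|\wt J-J|<\eps/4$, and all critical points of $\wt J$ with values in $[a-3\eps/4,b]$ are close to $Z$. So they are nondegenerate and finite in number. By the lower semicontinuity of the index, each has index greater than $q$.

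Choose regular values $a'\in(a-3\eps/4,a-\eps/4)$ and $b'\in(b-3\eps/4,b-\eps/4)$ of $\wt J$. The Morse inequalities \cite[Chapter I]{Chang} give $H_q(\{\wt J\le b'\},\{\wt J\le a'\})=0$. Since
\[
(|\sigma|,|\partial\sigma|)\subset(\{\wt J\le b'\},\{\wt J\le a'\})\subset(J^b,J^a),
\]
the class of $\sigma$ is zero.
\end{proof}

In the rest of this section $U$, $E$ and $m$ are as in Theorem \ref{th:partner}, and we may assume that $U>0$ for large $r$. Note that $m\ge1$ because $J''(U)[U,U]<0$. Let $X^-\subset X$ be the span of the eigenfunctions of $L_U$ with negative eigenvalues, so that $\dim X^-=m$. We have the $L^2$-orthogonal decomposition
\[
X=X^-\oplus\R\,\partial_zU\oplus X^+ .
\]
The essential spectrum of $L_U$ is $[1,\infty)$ and $U$ is nondegenerate, so $J''(U)$ is coercive on $X^+$.

\begin{Lem}\label{lem:local}
There are $\delta>0$ and $\eta\in(0,c_0/4)$ such that the disk
\[
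D:=\{U+v:v\in X^-,\ \|v\|\le\delta\}
\]
satisfies $D\setminus\{U\}\subset J^E$ and $\partial D\subset J^{E-\eta}$, and its class in $H_m(J^{E+\eta},J^{E-\eta})$ is not zero.
\end{Lem}

\begin{proof}
By Taylor's formula there are $\mu,C>0$ such that, if $d>0$ is small, $v^\pm\in X^\pm$ and $\|v^\pm\|\le d$, then
\begin{equation}\label{eq:taylor}
J(U+v^-)\le E-\mu\|v^-\|^2,\qquad J(U+v^-+v^+)\ge E+\mu\|v^+\|^2-C\|v^-\|^2 .
\end{equation}
The function $G(s,u):=\int_{\R^N}u\,\tau_s\partial_zU\,dx$ is of class $\mathcal C^1$. It vanishes exactly when $\tau_{-s}u-U\in X^-\oplus X^+$, and $\partial_sG(0,U)=|\partial_zU|_2^2\ne0$. Moreover, $\|\tau_sU-U\|$ is small only if $s$ is small. By the implicit function theorem, for small $d$ the map $(s,v)\mapsto\tau_s(U+v)$ is therefore a homeomorphism from $\R\times\{v\in X^-\oplus X^+:\|v\|<3d\}$ onto an open subset of $X$.

Fix such a $d<\|U\|/3$. Choose $\delta\in(0,d)$ with $C\delta^2\le\mu d^2/2$, and then $0<\eta<\min\{\mu\delta^2,\mu d^2/2,c_0/4\}$. The first two assertions follow from \eqref{eq:taylor}. Let
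\[
T:=\{\tau_s(U+v^-+v^+):s\in\R,\ \|v^-\|\le\delta,\ \|v^+\|\le d\}.
\]
For such an element $u$ we have $\langle u,\tau_sU\rangle\ge\|U\|^2/3$. So $s$ stays bounded along a convergent sequence in $T$, and $T$ is closed.

Let $S$ be the $m$-sphere obtained from $X^-$ by collapsing $\{\|v\|\ge\delta\}$ to a point $*$. Define $g:J^{E+\eta}\to S$ by $g(u):=v^-$ for $u\in T$ and $g(u):=*$ otherwise. By \eqref{eq:taylor}, the part of $\partial T$ where $\|v^+\|=d$ does not meet $J^{E+\eta}$, so $g$ is continuous. Again by \eqref{eq:taylor}, $g(J^{E-\eta})\subset S\setminus\{0\}$. The restriction of $g$ to $D$ induces an isomorphism $H_m(D,\partial D)\to H_m(S,S\setminus\{0\})$, and the conclusion follows.
\end{proof}

Put $\omega:=U_0$ and $\omega_s:=\tau_s\omega$, and fix $t_0>1$ with $J(t_0\omega)<-c_0$. The functional $J$ is Lipschitz on bounded sets and additive on functions with disjoint supports. Approximating by compactly supported functions, we get
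\begin{equation}\label{eq:add}
J(u+t\omega_s)\to J(u)+J(t\omega)\quad\text{as }s\to\infty,
\end{equation}
uniformly for $t\in[0,t_0]$ and $u$ in a compact set. On $D$ we need a sharper estimate.

\begin{Lem}\label{lem:attract}
If $s$ is large enough, then $J(u+t\omega_s)<E+c_0$ for all $u\in D$ and $t\in[0,t_0]$.
\end{Lem}

\begin{proof}
By (R2), $\omega$ is comparable to $(1+|x|)^{-(N-1)/2}e^{-|x|}$, $|U|\le C\omega$, and $U/\omega\to A>0$ at infinity. Eigenfunctions of $L_U$ with negative eigenvalues are $O(e^{-\kappa|x|})$ for some $\kappa>1$. Hence $|v|\le C\|v\|\omega$ for $v\in X^-$.

Let $\eps_s:=\omega(0,s)$. Then
\[
\omega(y,z\pm s)\le C\eps_s(1+|x|)^{(N-1)/2}e^{|x|},\qquad \eps_s^{-1}U(y,z+s)\to Ae^{-z}\ \text{ pointwise}.
\]
Since $p-1>1$, the first bound gives $\int\omega^{p-1}\omega_s\,dx=\int\omega_s^{p-1}\omega\,dx\le C\eps_s$. By the equations for $U$ and $\omega_s$ and dominated convergence,
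\begin{equation}\label{eq:inter}
\int_{\R^N}|U|^{p-2}U\omega_s\,dx=\langle U,\omega_s\rangle=\int_{\R^N}\omega_s^{p-1}U\,dx=(A_1+o(1))\eps_s,
\end{equation}
where $A_1:=A\int\omega^{p-1}e^{-z}\,dx>0$.

Let $\theta:=\min\{2,p/2\}>1$. For real $a,b$ in a bounded set,
\[
\Big|\tfrac1p\big(|a+b|^p-|a|^p-|b|^p\big)-|a|^{p-2}ab-|b|^{p-2}ab\Big|\le C|ab|^\theta .
\]
Indeed, if $|b|\le|a|$, the left-hand side is at most $C(|a|^{p-2}b^2+|a||b|^{p-1})\le C|a|^{p-\theta}|b|^\theta$, and $p-\theta\ge\theta$. For $1<\theta'<\theta$ we have $(\omega\omega_s)^\theta\le Ce^{-\theta's}e^{-(\theta-\theta')|x|}$, so $\int(\omega\omega_s)^\theta\,dx=o(\eps_s)$.

Using $\langle u,\omega_s\rangle=\int\omega_s^{p-1}u\,dx$ we obtain, uniformly for $u=U+v\in D$ and $t\in[0,t_0]$,
\[
J(u+t\omega_s)=J(u)+J(t\omega)+(t-t^{p-1})\int_{\R^N}\omega_s^{p-1}u\,dx-t\int_{\R^N}|u|^{p-2}u\,\omega_s\,dx+o(\eps_s).
\]
Since $\big||u|^{p-2}u-|U|^{p-2}U\big|\le C\|v\|\omega^{p-1}$, it follows from \eqref{eq:inter} that
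\[
J(u+t\omega_s)\le E+c_0+\eps_s\big(-A_1+C(|t-1|+\|v\|)+o(1)\big).
\]
This proves the assertion where $C(|t-1|+\|v\|)\le A_1/2$. On the rest of $D\times[0,t_0]$ the supremum of $J(u)+J(t\omega)$ is smaller than $E+c_0$, and \eqref{eq:add} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:partner}]
Suppose that both intersections are empty, and put $a:=E-\frac32c_0$. By Lemma \ref{lem:vanish}, $H_{m-1}(J^{E-\eta},J^a)=0$. Regard $D$ as a singular chain. Since $\partial D$ is a cycle in $J^{E-\eta}$, there is an $m$-chain $\sigma'$ in $J^{E-\eta}$ such that $\sigma:=D+\sigma'$ has its boundary in $J^a$.

Let $h(u,t):=u+t\omega_s$. By \eqref{eq:add} and Lemma \ref{lem:attract}, we can fix $s$ so large that
\[
h(|\sigma|\times[0,t_0])\subset J^{E+c_0},\qquad h(|\partial\sigma|\times[0,t_0])\cup h(|\sigma|\times\{t_0\})\subset J^{E-\eta}.
\]
For the second inclusion we have used $a+c_0<E-\eta$ and $E+J(t_0\omega)<E-\eta$. By compactness, the first image is contained in $J^b$ for some $b\in(E+\eta,E+c_0)$. Thus $h$ deforms the relative cycle $\sigma$ into $J^{E-\eta}$, and
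\[
[D]=[\sigma]=0\quad\text{in }H_m(J^b,J^{E-\eta}).
\]

On the other hand, $H_{m+1}(J^b,J^{E+\eta})=0$ by Lemma \ref{lem:vanish}. The exact sequence of the triple $(J^b,J^{E+\eta},J^{E-\eta})$ shows that $H_m(J^{E+\eta},J^{E-\eta})\to H_m(J^b,J^{E-\eta})$ is injective. This contradicts Lemma \ref{lem:local}.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

We begin with some consequences of (R2) and (R3). Removing the outermost nodal component of $U_{k+1}$ leaves an admissible family for $c_k$. The removed component lies on the Nehari manifold, so
\begin{equation}\label{eq:gap}
c_{k+1}\ge c_k+c_0 .
\end{equation}
Testing (R3) with multiples of $k+1$ fixed smooth functions supported in disjoint annuli, we see that
\begin{equation}\label{eq:bdd}
\sup\{c_k:p_1\le p<2^*\}<\infty\quad\text{for every }k\ge0\text{ and }p_1\in(2,2^*).
\end{equation}
By the Sobolev inequality, $c_0$ is bounded away from $0$ for $p$ in compact subsets of $(2,2^*)$.

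If $w\in X$ is a sign-changing solution, then $J''(w)$ is negative definite on the span of the positive and the negative part of $w$. So the only solutions with $m(w)=1$ are $\pm\tau_sU_0$. In the same way the nodal components of $U_k$ show that $m(U_k)\ge k+1$.

For each $\ell\ge0$ there is, up to sign, exactly one $L^2$-normalized spherical harmonic $Y_\ell$ of degree $\ell$ which is invariant under $O(N-1)$. Write $v\in X$ as $v=\sum_\ell r^{-\nu}\phi_\ell(\log r)Y_\ell$. Then $\phi_\ell\in H^1(\R)$ by Hardy's inequality, and for every bounded radial $V$
\begin{equation}\label{eq:EF}
\int_{\R^N}(|\nabla v|^2-Vv^2)\,dx=\sum_{\ell\ge0}\int_\R\Big(\phi_\ell'(t)^2+\big((\ell+\nu)^2-e^{2t}V(e^t)\big)\phi_\ell(t)^2\Big)\,dt .
\end{equation}
Each degree occurs only once, so eigenvalues in $X$ are counted as for a radial potential in the plane. The first half of the next proof follows the treatment of that case in \cite{CKMW}.

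\begin{Lem}\label{lem:index}
There is $C>0$ such that $m(U_k)\le Cc_k^{2/N}$ for all $k\ge0$. The constant can be chosen uniformly for $p$ in a compact subset of $(2,2^*)$.
\end{Lem}

\begin{proof}
Let $U=U_k$ and $V:=\max\{(p-1)|U|^{p-2}-1,0\}$. Denote by $-\kappa_j^2$, $\kappa_j>0$, the negative eigenvalues of $-\frac{d^2}{dt^2}-e^{2t}V(e^t)$ on $\R$. The one-dimensional Lieb--Thirring inequality with exponent $1/2$ \cite{HLT} states that $\sum_j\kappa_j\le\frac12\int_\R e^{2t}V(e^t)\,dt$. Since $\nu\ge1/2$, there are at most $2\kappa$ integers $\ell\ge0$ with $\ell+\nu<\kappa$. So by \eqref{eq:EF},
\[
m(U)\le\#\{(j,\ell):\ell+\nu<\kappa_j\}\le2\sum_j\kappa_j\le\int_0^\infty V(r)\,r\,dr .
\]

Let $B:=\int_0^\infty|U|^pr^{N-1}\,dr$, which is a constant multiple of $c_k$. We have $V\le(p-1)|U|^{p-2}$. We also have $V\le C|U|^p$, because $V=0$ where $|U|\le(p-1)^{-1/(p-2)}$. We use the first bound and H\"older's inequality on $(0,R)$, and the second bound on $(R,\infty)$. As $2N-(N-2)p>0$, this gives
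\[
\int_0^\infty V(r)\,r\,dr\le CB^{\frac{p-2}p}R^{\frac{2N-(N-2)p}{p}}+CBR^{2-N}.
\]
For $R=B^{1/N}$ both terms are multiples of $B^{2/N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The set $\cP=\bigcup_k\cP_k$ is countable by Proposition \ref{prop:nondeg}. Nonradial solutions change sign by (R2), and \eqref{eq:ratio} implies $J(u)>L$. It therefore suffices to prove the second assertion.

Fix $L$, $\alpha$ and a compact interval $I\subset(2,2^*)$. Choose an integer $m_0\ge3$ such that
\begin{equation}\label{eq:m0}
(m-1)^\alpha+2^\alpha\le m^\alpha\quad\text{for all }m\ge m_0 .
\end{equation}
By \eqref{eq:bdd} there is $M$ such that $M\ge2^\alpha L+2c_0$ and $M\ge c_{m_0}$ for all $p\in I$. By Lemma \ref{lem:index} and \eqref{eq:gap},
\[
\frac{c_k}{m(U_k)^\alpha}\ge C^{-\alpha}\big((k+1)c_0\big)^{1-2\alpha/N}\to\infty\quad\text{as }k\to\infty,
\]
uniformly on $I$. Let $k=k(p)$ be the \emph{smallest} integer with $c_k>M\,m(U_k)^\alpha$. Then $m_0<k(p)\le k_1$, where $k_1$ does not depend on $p\in I$.

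The set $I\cap(\cP_0\cup\cdots\cup\cP_{k_1})$ is finite. Let $p\in I$ lie outside it, and suppose that
\begin{equation}\label{eq:contra}
J(w)\le L\,m(w)^\alpha\quad\text{for every nonradial solution }w\in X .
\end{equation}
Put $E:=c_k$ and $m:=m(U_k)$. Then $m>m_0$ and $E>Mm^\alpha$. Since $U_k$ is nondegenerate, Theorem \ref{th:partner} gives nontrivial solutions $w_1,\ldots,w_l\in X$ such that, with $n_i:=m(w_i)$ and $c:=\sum_iJ(w_i)$, one of the following holds:
\begin{itemize}
\item[(a)] $\sum_in_i\le m-1$ and $E-2c_0<c<E$;
\item[(b)] $\sum_in_i\le m+1$ and $E<c<E+c_0$.
\end{itemize}
If some $w_i$ were a translate of $\pm U_j$ with $j\ge k$, then by \eqref{eq:gap} either $c=E$ or $c\ge E+c_0$. Both are excluded. So each $w_i$ is nonradial or a translate of $\pm U_j$ with $j<k$. By \eqref{eq:contra} and the minimality of $k$,
\[
J(w_i)\le Mn_i^\alpha\quad\text{for all }i .
\]

In case (a) we get $c\le M(m-1)^\alpha\le Mm^\alpha-M<E-2c_0$, a contradiction.

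In case (b) let $n_1$ be the largest of the $n_i$. Suppose first that $n_1\le m-1$. Then
\[
\sum_in_i^\alpha\le(m-1)^\alpha+2^\alpha .
\]
This is clear if $n_1=1$. If $n_1\ge2$, the sum is at most $n_1^\alpha+(m+1-n_1)^\alpha$, which is a convex function of $n_1\in[2,m-1]$. Now \eqref{eq:m0} gives $c\le Mm^\alpha<E$, a contradiction.

Suppose finally that $n_1\ge m$. Then $l=1$, or $l=2$ and $n_2=1$. In the latter case $w_2$ is a ground state, so in both cases $c\le J(w_1)+c_0$. If $w_1$ is a translate of $\pm U_j$ with $j<k$, then $J(w_1)\le E-c_0$ by \eqref{eq:gap}. If $w_1$ is nonradial, then
\[
J(w_1)\le L(2m)^\alpha\le Mm^\alpha-c_0<E-c_0 .
\]
Hence $c\le E$, which is again a contradiction. So \eqref{eq:contra} is false.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
It suffices to consider \eqref{eq:system}, since \eqref{eq:norm} is the case $K=1$, $\beta_{1,1}=1$. Let $u$ be a nonradial solution given by Theorem \ref{th:main}, and put $w:=(\lambda/b)^{1/(p-2)}u(\sqrt\lambda\,\cdot)$ for $\lambda>0$. Then $-\Delta w+\lambda w=b|w|^{p-2}w$ and
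\[
|w|_2^2=b^{-\frac2{p-2}}\lambda^{\frac2{p-2}-\frac N2}|u|_2^2 .
\]
As $p\ne2+4/N$, there is exactly one $\lambda$ with $|w|_2=1$. For this value, $(\rho_1w,\ldots,\rho_Kw)$ solves \eqref{eq:system} with $\lambda_1=\cdots=\lambda_K=\lambda$. By the Poho\v{z}aev identity $|u|_2^2$ is a fixed positive multiple of $J(u)$. So different energies give different multipliers.
\end{proof}

\begin{Rem}\label{rem:cubic}
For a given $p$, Theorem \ref{th:partner} yields a criterion which involves only $U_0$ and $U_1$. If $U_1$ is nondegenerate and $c_1\ge(m(U_1)+1)c_0$, then there is a nonradial solution in $X$ with energy below $c_1+c_0$. Indeed, otherwise all the $w_i$ above, now with $k=1$, would be ground states. Then $c\le(m-1)c_0\le E-2c_0$ in case (a), and $c\le(m+1)c_0\le E$ in case (b). For the cubic equation in $\R^3$ these hypotheses could be tested by a validated computation for ordinary differential equations. We have not carried this out.
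\end{Rem}

\appendix

\section{Nondegeneracy of the radial solutions}\label{app}

Fix $k\ge0$. We consider the pair of equations
\begin{gather}
u''+\frac{N-1}ru'-u+|u|^{p-2}u=0,\label{eq:ode}\\
\psi''+\frac{N-1}r\psi'-\Big(1+\frac{\ell(\ell+N-2)}{r^2}\Big)\psi+(p-1)|u|^{p-2}\psi=0 .\label{eq:lin}
\end{gather}
Let $G_\ell(r):=r^{-\nu}K_{\ell+\nu}(r)$, where $K_{\ell+\nu}$ is the modified Bessel function. This is the decaying solution to \eqref{eq:lin} with $u=0$. For $u=U_k$, let $\psi_0$ and $\psi_\infty$ be the solutions to \eqref{eq:lin} with $\psi_0/r^\ell\to1$ as $r\to0$ and $\psi_\infty/G_\ell\to1$ as $r\to\infty$. The Wronskian
\[
\cW_\ell(p):=r^{N-1}(\psi_0\psi_\infty'-\psi_0'\psi_\infty)
\]
does not depend on $r$. It vanishes if and only if the kernel of $L_{U_k}$ contains a nonzero function of the form $\psi(r)Y_\ell$.

The nonlinearity is not smooth at $u=0$, so the next statement needs a proof.

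\begin{Lem}\label{lem:analytic}
$\cW_\ell$ is real analytic on $(2,2^*)$.
\end{Lem}

\begin{proof}
Fix $p_0\in(2,2^*)$ and let $U$ be the corresponding $U_k$. Put $a_0:=U(0)\ne0$ and $b_0:=\lim_{r\to\infty}U/G_0>0$.

\emph{Near infinity.} Write $u=G_0\phi$ and $\psi=G_\ell\chi$, and let
\[
(T_\ell f)(r):=\int_r^\infty\frac1{t^{N-1}G_\ell(t)^2}\int_t^\infty s^{N-1}G_\ell(s)^2f(s)\,ds\,dt .
\]
The solutions with $\phi\to b>0$ and $\chi\to1$ are determined by
\[
\phi=b-T_0(G_0^{p-2}\phi^{p-1}),\qquad \chi=1-(p-1)T_\ell(G_0^{p-2}\phi^{p-2}\chi).
\]
For large $r$ the function $r^{N-1}G_\ell^2$ is comparable to $e^{-2r}$, and $|G_0^{p-2}|$ decays exponentially, uniformly for complex $p$ near $p_0$. Hence, for $r_2$ large and complex $(b,p)$ near $(b_0,p_0)$, the right-hand sides define a holomorphic contraction of a small ball about $(b_0,1)$ in $\mathcal C_b([r_2,\infty),\C^2)$. Its fixed point is holomorphic in $(b,p)$. For real parameters we obtain a decaying solution $u_\infty(r;b,p)>0$ on $[r_2,\infty)$, and $u_\infty(\cdot\,;b_0,p_0)=U$.

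\emph{Near zero.} Write $\psi=r^\ell\chi$. The solutions with $u(0)=a$ and $\chi(0)=1$ satisfy
\begin{align*}
u(r)&=a+\int_0^rt^{1-N}\int_0^ts^{N-1}(1-|u|^{p-2})u\,ds\,dt,\\
\chi(r)&=1+\int_0^rt^{1-N-2\ell}\int_0^ts^{N+2\ell-1}\big(1-(p-1)|u|^{p-2}\big)\chi\,ds\,dt .
\end{align*}
For $u$ near $a_0$ we read $|u|^{p-2}$ as $(\pm u)^{p-2}$. The same contraction argument on a short interval $[0,r_1]$ gives holomorphic dependence on $(a,p)$. Denote the solution to \eqref{eq:ode} by $u_0(r;a,p)$.

\emph{From $r_1$ to $r_2$.} On intervals where $U\ne0$ the system \eqref{eq:ode}--\eqref{eq:lin} is analytic, so analytic dependence on $(a,p)$ is preserved. At a zero of $U$ we have $U'\ne0$. For small $\eps>0$, the radius at which the solution enters the strip $|u|\le\eps$ is analytic in $(a,p)$ by the implicit function theorem. Inside the strip we take $u\in[-\eps,\eps]$ as the independent variable and $(r,u',\psi,\psi')$ as the unknowns. The right-hand side of the resulting system is continuous in $u$, and it is holomorphic in the unknowns and in $p$ for $\operatorname{Re}p>2$. By Picard iteration, the exit data depend holomorphically on the entry data and on $p$. After crossing the $k$ zeros we conclude that $(u,u',\psi,\psi')(r_2)$ is real analytic in $(a,p)$.

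\emph{Matching.} The map
\[
F(a,b,p):=\big(u_0-u_\infty,\ u_0'-u_\infty'\big)(r_2)
\]
is real analytic and vanishes at $(a_0,b_0,p_0)$. Its Jacobian with respect to $(a,b)$ at this point is, up to sign, the Wronskian of $\partial_au_0$ and $\partial_bu_\infty$. These are nonzero solutions to \eqref{eq:lin} with $\ell=0$, the first regular at $0$ and the second decaying. By (R1) they are linearly independent.

The implicit function theorem now gives analytic functions $a(p)$, $b(p)$ with $F=0$. For $p$ near $p_0$ the corresponding solution has exactly $k$ zeros and is positive for large $r$, so it is $U_k$ by (R1). Evaluating $\cW_\ell$ at $r=r_2$, we see that it is analytic near $p_0$.
\end{proof}

To see that $\cW_\ell\not\equiv0$ for $\ell\ge2$, we let $p\to2^*$. The Morse index of radial solutions to the Lane--Emden problem in a ball was computed in this limit in \cite{DIP}. For our purpose a pointwise estimate is enough.

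\begin{Lem}\label{lem:critical}
If $p$ is close enough to $2^*$, then $\cW_\ell(p)\ne0$ for all $\ell\ge2$.
\end{Lem}

\begin{proof}
Write $U=U_k$. By \eqref{eq:EF} it suffices to show that
\begin{equation}\label{eq:point}
r^2\big((p-1)|U(r)|^{p-2}-1\big)<(2+\nu)^2=\tfrac14(N+2)^2\quad\text{for all }r>0 .
\end{equation}
Let $\gamma:=N/p-\nu$, so that $\gamma\to0^+$ as $p\to2^*$. By \eqref{eq:bdd}, $\|U\|^2=|U|_p^p$ stays bounded in this limit. The Poho\v{z}aev function
\[
P(r):=r^N\Big(\frac12U'^2-\frac12U^2+\frac1p|U|^p\Big)+\nu r^{N-1}UU'
\]
vanishes at $0$ and at infinity, and $P'=r^{N-1}(\gamma|U|^p-U^2)$. Therefore $P\le C\gamma$ and $|U|_2^2\le C\gamma$.

Fix $r_0\in(0,1)$ with $N(1+r_0^2/\nu^2)<N+2$. The radial inequality $r^{N-1}U(r)^2\le C|U|_2|\nabla U|_2$ of \cite{Strauss} shows that $U\to0$ uniformly on $[r_0,\infty)$. So \eqref{eq:point} holds there for $p$ close to $2^*$.

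Let $r\le r_0$ and $\xi:=r^2|U(r)|^{p-2}$. Completing the square in $U'$, we obtain
\[
r^{N-2}U^2\Big(\frac\xi p-\frac{\nu^2+r_0^2}2\Big)\le P(r)\le C\gamma .
\]
Since $r<1$ and $N-2<4/(p-2)$, we have $r^{N-2}U^2\ge\xi^{2/(p-2)}$. It follows that $\xi\le\frac p2(\nu^2+r_0^2)+o(1)$, uniformly in $r\le r_0$. As $p(p-1)/2\to N(N+2)/(4\nu^2)$, we get
\[
(p-1)\xi\le\frac{N(N+2)}4\Big(1+\frac{r_0^2}{\nu^2}\Big)+o(1),
\]
and \eqref{eq:point} follows from the choice of $r_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nondeg}]
The kernel of $L_{U_k}$ in $X$ is spanned by functions $\psi(r)Y_\ell$. For $\ell=0$ there are none, by (R1). For $\ell=1$ the solutions to \eqref{eq:lin} which are regular at $0$ are the multiples of $U_k'$, and they give $\partial_zU_k$. So $p\in\cP_k$ if and only if $\cW_\ell(p)=0$ for some $\ell\ge2$. By Lemmas \ref{lem:analytic} and \ref{lem:critical}, each of these functions has only finitely many zeros in a compact interval $I\subset(2,2^*)$.

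If $\psi Y_\ell\ne0$ belongs to the kernel, then by \eqref{eq:EF} the form $J''(U_k)$ is negative definite on the span of $\psi Y_0,\ldots,\psi Y_{\ell-1}$. Hence $\ell\le m(U_k)$, which is bounded on $I$ by Lemma \ref{lem:index} and \eqref{eq:bdd}. So only finitely many $\ell$ can contribute, and $\cP_k\cap I$ is finite.
\end{proof}

\end{document}
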